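# Asymptotic completeness and its failure for the defocusing NLS in weighted spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study large-data scattering for $i\partial_tu+\frac12\Delta u=|u|^pu$ on $\mathbb R^d$, where $2/d<p<4/d$. We prove asymptotic completeness in the conformal space $\Sigma$ for an explicit range of powers below the Strauss exponent, in every dimension. The proof rests on a new monotonicity formula built from optimal transport. We then show that completeness in $\Sigma$ fails for generic data when $d\ge3$ and $p<4/(d+2)$. Finally, we prove the conjecture of Guo, Shen, Wu and Yang that the three-dimensional quadratic equation is asymptotically complete in its scaling-critical weighted space.

## 1. Introduction

Consider
$$i\partial_tu+\tfrac12\Delta u=F(u):=|u|^pu,\qquad u(0)=u_0,\qquad \tfrac2d<p<\tfrac4d.\tag{1.1}$$
Write $S(t)=e^{it\Delta/2}$, $J(t)=x+it\nabla$ and
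$$a=2-\tfrac{dp}2\in(0,1).$$
The spaces $\Sigma$ and $\dot\Sigma^{1/2}$ have norms $\|f\|_2+\|\nabla f\|_2+\|xf\|_2$ and $\||x|^{1/2}f\|_2$. A solution *scatters* in a space if $S(-t)u(t)$ has limits $u_\pm$ in that space as $t\to\pm\infty$.

### Previously known results

Data in $\Sigma$ give global solutions. These scatter in $L^2$ (Tsutsumi–Yajima [TY]) and in $H^1$ (Burq–Georgiev–Tzvetkov–Visciglia [BGTV]). The pseudo-conformal law of Ginibre and Velo gives $\|J(t)u\|_2\lesssim\langle t\rangle^{a/2}$. From this law, Tsutsumi [T], Cazenave–Weissler [CW] and Nakanishi–Ozawa [NO] obtained scattering in $\Sigma$ when $p$ is at least the Strauss exponent
$$p_{\rm St}(d)=\frac{2-d+\sqrt{d^2+12d+4}}{2d}.$$

When $p>\max(\frac2d,\frac4{d+2})$, the wave operators $u_\pm\mapsto u_0$ exist on $\Sigma$ and small data scatter in $\Sigma$ [CW, C]. Large-data scattering in $\Sigma$ has been open for every $p\in(2/d,p_{\rm St})$. The paper [BGTV] asks whether at least $u_\pm\in\Sigma$ throughout this range. Simulations by Carles and Maierhofer [CM] suggest failure for some powers, and [BFGV] gives a conditional criterion.

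For $d=3$ and $p=1$ the scaling-critical weighted space is $\dot\Sigma^{1/2}$. Killip, Masaki, Murphy and Visan [KMMV] proved scattering under the assumption that the critical norm stays bounded. Shen and Wu [SW] proved global existence, without scattering, for radial data. Guo, Shen, Wu and Yang [GSWY] solved the final data problem on $(0,\infty)$ for radial data, without reaching $t=0$. They conjectured [GSWY, Remark 1.7] that the wave operators are well defined on $\dot\Sigma^{1/2}$ and onto.

### New results

Let
$$p_*(d)=\frac{2-3d+\sqrt{9d^2+84d+4}}{4d}$$
be the positive root of $2dp^2+(3d-2)p=12$. Then $\max(\frac2d,\frac4{d+2})<p_*<p_{\rm St}$ for every $d$.

| $d$ | 1 | 2 | 3 |
|---|---|---|---|
| $p_{\rm St}$ | 2.562 | 1.414 | 1 |
| $p_*$ | 2.212 | 1.303 | 0.946 |

**Theorem A (completeness below the Strauss exponent).** Let $u_0\in\Sigma$.

1. If $d\ge2$, or if $d=1$ and $p\le16/5$, then $\|J(t)u(t)\|_2\le C(u_0)\langle t\rangle^{a/3}$.
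2. If $d\ge1$ and $p_*(d)<p<4/d$, then $u$ scatters in $\Sigma$. Hence the wave operators are bijections of $\Sigma$.

**Theorem B (generic failure).** Let $d\ge3$ and $\frac2d<p<\frac4{d+2}$. For all $u_0$ in a dense $G_\delta$ subset of $\Sigma$, neither $xu_+$ nor $xu_-$ belongs to $L^2$.

In particular, scattering in $\Sigma$ fails for arbitrarily small data, and the question of [BGTV] has a negative answer.

**Theorem C (the critical conjecture).** Let $d=3$ and $p=1$. Every $u_0\in\dot\Sigma^{1/2}$ generates a global solution, unique in the class
$$S(-t)u\in C(\mathbb R;\dot\Sigma^{1/2}),\qquad |t|^{-1/4}S(t)|x|^{1/2}S(-t)u\in L^2_{\rm loc}(\mathbb R;L^3).$$
This solution scatters in $\dot\Sigma^{1/2}$. The maps $u_0\mapsto u_\pm$ are locally bi-Lipschitz bijections of $\dot\Sigma^{1/2}$.

Theorem C assumes no symmetry, smallness or a priori bound. Theorems A and B leave completeness in $\Sigma$ undecided for the powers $p>2/d$ with $\frac4{d+2}\le p\le p_*$.

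We use the standard $L^2$, $H^1$ and $\Sigma$ Cauchy theory, the conservation laws, and the Strichartz estimates [C, KT]. Sections 3–5 are independent of each other, and auxiliary notation is local to each.

## 2. The pseudo-conformal picture

By time reversal it suffices to treat $t>0$. The function
$$U(s,x)=\mathcal Tu(s,x)=(is)^{-d/2}e^{i|x|^2/2s}\,\bar u(1/s,x/s)$$
solves
$$i\partial_sU+\tfrac12\Delta U=s^{-a}F(U).\tag{2.1}$$
With $t=1/s$ we have
$$S(-s)U(s)=\mathcal F^{-1}\overline{S(-t)u(t)}.\tag{2.2}$$
In particular $\|\nabla U(s)\|_2=\|J(t)u(t)\|_2$ and $\|J(s)U(s)\|_2=\|\nabla u(t)\|_2$. The involution $\mathcal T$ preserves Strichartz norms of solutions and dual Strichartz norms of error terms.

If $u_0\in\Sigma$, we call $U$ a *$\Sigma$-solution*. By [TY] it extends continuously in $L^2$ to $s=0$, with $U(0)=\mathcal F^{-1}\bar u_+$. Put
$$K=\tfrac12\|\nabla U\|_2^2,\qquad P=\tfrac2{p+2}\|U\|_{p+2}^{p+2}.$$
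The pseudo-conformal law reads
$$(s^aK+P)'=as^{a-1}K.\tag{2.3}$$
Thus $s^aK+P$ is nondecreasing, and $K+s^{-a}P$ decreases to $\frac12\|xu_0\|_2^2$ as $s\to\infty$.

For a real cutoff $\chi$, local conservation of mass gives
$$\big|\partial_s\|\chi U\|_2\big|\le\|\nabla\chi\|_\infty\|\nabla U\|_{L^2(\operatorname{supp}\chi)}.\tag{2.4}$$
If $p\le1$ and $z,w\in\mathbb C$, then
$$\big|\operatorname{Im}[(F(z+w)-F(z))\bar w]\big|=\big||z+w|^p-|z|^p\big|\,|\operatorname{Im}z\bar w|\le|z|^p|w|^2,\tag{2.5}$$
because $|\theta^p-1|\le|\theta-1|$ for $\theta\ge0$.

## 3. Proof of Theorem A

We prove a virial inequality whose multiplier is the optimal map in one step of the Jordan–Kinderlehrer–Otto scheme [JKO], started from $|U(s)|^2$. The pressure is handled by McCann's displacement convexity [M]. Serre [Se] used optimal maps as multipliers for classical gases. The main new point is that the quantum pressure also has a favorable sign.

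Set
$$m=\frac p2,\qquad \mathcal P(r)=\frac1{m+1}\int r^{m+1},\qquad \Pi(r)=\frac m{m+1}r^{m+1}.$$
Then $P=\mathcal P(|U|^2)$.

### 3.1. A static inequality

Let $r$ be a smooth positive function on a torus $\mathbb R^d/L\mathbb Z^d$, and let $\tau>0$. Define
$$\mathcal M(\tau,r)=\min_\nu\big\{\tfrac12W_2^2(r,\nu)+\tau\mathcal P(\nu)\big\}.$$
Here $W_2$ is the quadratic Wasserstein distance and $\nu\ge0$ has the same mass as $r$. A minimizer $\nu$ exists by the direct method. Let $T$ be the optimal map from $r$ to $\nu$, lifted so that $T(x)-x$ is periodic, and put $h=\nu^m$.

**Lemma 3.1.** The density $\nu$ is smooth and positive. The map $T$ is a smooth diffeomorphism, and $\Phi=DT$ is symmetric and positive definite. Moreover,
$$T^{-1}(y)=y+\tau\nabla h(y),\qquad |T(x)-x|^2\le2\tau\|r\|_\infty^m.$$

*Proof.* Let $\psi$ be the Lipschitz Kantorovich potential for which $T(x)$ minimizes $y\mapsto\frac12\operatorname{dist}(x,y)^2-\psi(y)$ for almost every $x$. It is unique up to a constant because $r>0$. The standard first-order condition [Sa, Chapter 7] is $\tau\nu^m=(C-\psi)_+$.

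Thus $\nu$ is Hölder continuous and is smallest at a maximum point $y_0$ of $\psi$. The minimizing property gives $\operatorname{dist}(x,T(x))\le\operatorname{dist}(x,y_0)$. So $T$ sends $B(y_0,\delta)$ into $B(y_0,2\delta)$, and therefore $\nu(y_0)\ge2^{-d}r(y_0)>0$.

On the torus, positive $C^{k,\alpha}$ densities have $C^{k+2,\alpha}$ potentials (Caffarelli's theory; see [CE]). Since $\tau h=C-\psi$, iteration gives smoothness and the formula for $T^{-1}$.

At a maximum of $h$ we have $\nu=(r\circ T^{-1})\det(I+\tau D^2h)\le\|r\|_\infty$. Comparing $y=T(x)$ with $y=x$ gives $\frac12|T(x)-x|^2\le\tau h(x)$, which proves the last claim. ∎

**Lemma 3.2.** Suppose that $m\le1$, or that $d=1$ and $m\le8/5$. Then
$$\mathcal I:=\int r\,\Phi:D^2(-\log r)\,dx\ge0.$$

*Proof.* Put $V=-\log r$ and $W=-\log\nu$. We differentiate the Monge–Ampère equation $V=W\circ T-\log\det\Phi$ twice, as in Kolesnikov [K]. This gives
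$$V_{ij}=\big(\Phi\,(D^2W\circ T)\,\Phi\big)_{ij}+\operatorname{tr}\big(\Phi^{-1}\partial_i\Phi\,\Phi^{-1}\partial_j\Phi\big)-\mathcal L\Phi_{ij},$$
where
$$\mathcal Lf=\Phi^{-1}:D^2f-(\nabla W\circ T)\cdot\nabla f=r^{-1}\operatorname{div}(r\Phi^{-1}\nabla f).$$
The last equality holds because $r\Phi^{-1}=(\nu\circ T)\operatorname{cof}\Phi$ and the cofactor matrix is divergence free.

Multiply by $r\Phi_{ij}$, sum, and integrate. The second term contributes a nonnegative amount because it is a Gram matrix in $i,j$. So does the third, after integration by parts. Changing variables, we obtain
$$\mathcal I\ge\int\nu\,D^2W:B^{-3}\,dy,\qquad B=I+\tau D^2h>0.\tag{3.1}$$
Note that $mD^2W=h^{-2}\nabla h\otimes\nabla h-h^{-1}D^2h$.

*The case $m\le1$.* We have $-\tau D^2h:(B^{-3}-I)=\operatorname{tr}[(I-B)(B^{-3}-I)]\ge0$. Hence
$$\mathcal I\ge-\frac1m\int\nu^{1-m}\Delta\nu^m=(1-m)\int\frac{|\nabla\nu|^2}\nu\ge0.$$

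*The case $d=1$, $m\le8/5$.* Put $\xi=\tau h'^2/h$ and $f=(1+\xi)^{-1/2}$. Then $mW''=(1+\xi-B)/(\tau h)$, and direct differentiation gives
$$\Big(\frac{\nu fh'}h\Big)'=\frac{\nu f^3}{\tau h}\Big[B-1-\frac\xi2+\Big(\frac1m-\frac12\Big)\xi(1+\xi)\Big].$$
This has integral zero, and $\frac1m-\frac12\ge\frac18$. So (3.1) yields
$$m\mathcal I\ge\int\frac\nu{\tau h}\Big\{(1+\xi-B)B^{-3}+f^3\Big(B-1-\frac\xi2+\frac{\xi^2}8\Big)\Big\}.$$
If $\sqrt{1+\xi}\le B\le1+\xi$, both terms in braces are nonnegative, since $\sqrt{1+\xi}\ge1+\xi/2-\xi^2/8$. Otherwise $(1+\xi-B)(B^{-3}-f^3)\ge0$, and their sum is at least $f^3\xi/2$. ∎

### 3.2. The virial inequality

**Proposition 3.3.** Let $U$ be a $\Sigma$-solution, with $p$ as in Theorem A(1). Let $\tau(s)$ be smooth, positive and convex. There is a measurable function $y(s)$ with $0\le y\le P$ such that, in distributions on $(0,\infty)$,
$$(\tau y)''\le2K-s^{-a}(P-y)+\tau''y.\tag{3.2}$$

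*Proof.* Assume $U\ne0$. Put $g=s^{-a}$, $\rho=|U|^2$, $j=\operatorname{Im}\bar U\nabla U$ and $R=\operatorname{Re}\nabla U\otimes\nabla\bar U$. The local conservation laws are
$$\partial_s\rho+\operatorname{div}j=0,\qquad\partial_sj+\operatorname{div}\big(R-\tfrac14D^2\rho+g\Pi(\rho)I\big)=0.$$

*Step 1: regularization.* For $L\ge1$ and $\epsilon>0$, write $f^L=\sum_{k\in\mathbb Z^d}f(\cdot+Lk)$ and $\mathcal Af=e^{\epsilon\Delta}f^L$. On the torus set
$$r=\mathcal A\rho>0,\qquad v=\mathcal Aj/r,\qquad\eta=\Pi(\rho^L)-\Pi(\rho)^L\ge0,\qquad\eta_\epsilon=e^{\epsilon\Delta}\eta.$$
Both $r$ and $v$ are $C^1$ in time with values in $C^\infty$.

On $Q=[-L/2,L/2]^d$, the function $(\rho^L-\rho)^{1/2}$ has $H^1(Q)$ norm at most $\|U\|_{H^1(\mathbb R^d\setminus Q)}$. By Sobolev embedding, $\mathcal P(\rho^L)\to P$ as $L\to\infty$. Hence $\|\eta\|_1=m(\mathcal P(\rho^L)-P)\to0$. Also $\mathcal P(e^{\epsilon\Delta}\rho)\le\mathcal P(r)\le\mathcal P(\rho^L)$, so $\mathcal P(r)\to P$ as $L\to\infty$ and $\epsilon\to0$. These limits are locally uniform in $s$.

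Cauchy–Schwarz, applied to $\bar U\nabla U=\frac12\nabla\rho+ij$, gives
$$\mathcal AR\ge rv\otimes v+\frac{\nabla r\otimes\nabla r}{4r}.$$
Jensen's inequality gives $\mathcal A\Pi(\rho)\ge\Pi(r)-\eta_\epsilon$. Therefore $r(\partial_sv+v\cdot\nabla v)=-\operatorname{div}\Xi$, where
$$\Xi:=\mathcal AR-rv\otimes v-\tfrac14D^2r+g\mathcal A\Pi(\rho)I\ \ge\ \tfrac14rD^2(-\log r)+g(\Pi(r)-\eta_\epsilon)I.\tag{3.3}$$

*Step 2: an upper barrier.* Let $M(s)=\mathcal M(\tau(s),r(s))$, which is continuous. Fix $s_0$, and take $\nu,T,\Phi$ corresponding to $(\tau(s_0),r(s_0))$. Let $X$ be the flow of $v$ with $X(s_0,x)=x$. It transports $r(s_0)$ to $r(s)$, so
$$M(s)\le\Gamma(s):=\tfrac12\int|X(s,x)-T(x)|^2r(s_0,x)\,dx+\tau(s)\mathcal P(\nu),$$
with equality at $s_0$. At that time,
$$\begin{aligned}\Gamma''&=\int r|v|^2+\int(I-\Phi):\Xi+\tau''\mathcal P(\nu)\\&=2K+dm\,gP-\int\Phi:\Xi+\tau''\mathcal P(\nu).\end{aligned}$$

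We bound $\int\Phi:\Xi$ from below using (3.3). The first term there contributes a nonnegative amount by Lemma 3.2. For the second, use $m(\operatorname{tr}\Phi-d)\ge m\log\det\Phi\ge1-(\det\Phi)^{-m}$ and a change of variables:
$$\int\Pi(r)\operatorname{tr}\Phi\ge dm\,\mathcal P(r)+\mathcal P(r)-\mathcal P(\nu).$$
For the third, $\|r\|_\infty\le C_\epsilon$ uniformly in $L$, so Lemma 3.1 gives
$$\int\eta_\epsilon\operatorname{tr}\Phi=d\int\eta_\epsilon-\int(T-x)\cdot\nabla\eta_\epsilon\le C_\epsilon(1+\sqrt\tau)\|\eta\|_1.$$
Finally, $\mathcal P(\nu)\le M/\tau$. Thus $\Gamma''(s_0)\le q(s_0)$, where
$$q=2K-g\mathcal P(r)+(g+\tau'')\frac M\tau+dm\,g(P-\mathcal P(r))+C_\epsilon g(1+\sqrt\tau)\|\eta\|_1.$$

*Step 3: passage to the limit.* The function $q$ is continuous, and a barrier exists at every $s_0$. By the maximum principle, $M$ minus a second primitive of $q$ is concave. So $M''\le q$ in distributions.

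Let $\epsilon\to0$, with $L\to\infty$ so fast that $C_\epsilon\|\eta\|_1\to0$ locally uniformly. Since $0\le M/\tau\le\mathcal P(r)$, a subsequence of $M/\tau$ has a weak-* limit $y$ in $L^\infty_{\rm loc}$. It satisfies $0\le y\le P$ and (3.2). ∎

### 3.3. The monotonicity formula

Put
$$\partial=s\frac d{ds},\qquad\mu=\frac a3,\qquad c=3-2a,\qquad k=s^aK,\qquad w=P-y\ge0,$$
and choose $\tau=s^{2-a}/(\mu(\mu+c))$. Multiplying (3.2) by $\mu(\mu+c)s^a$ gives
$$\partial(\partial+c)y\le\mu(\mu+c)(2k-w).$$
By (2.3), $\partial y=(3\mu-\partial)k-\partial w$. After this substitution the inequality factors as
$$(\partial-\mu)Z\ge0,\qquad Z:=(\partial+c-2\mu)k+(\partial+c+\mu)w.$$
Thus **$s^{-\mu}Z$ is a nondecreasing function of $s$.** In particular, on $(0,1)$,
$$(\partial+c-2\mu)(k+w)\le Z\le Cs^\mu.$$
Now $c-2\mu=3-8a/3>0$, and $0\le k+w\le k+P$ is bounded on $(0,1)$. Integrating from $0$ with the factor $s^{c-2\mu}$ gives $k+w\lesssim s^\mu$ almost everywhere. Since $k$ is continuous,
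$$\|\nabla U(s)\|_2\lesssim s^{-a/3}\qquad(0<s\le1).\tag{3.4}$$
This proves Theorem A(1).

### 3.4. Scattering

If $d=1$ and $p>16/5$, then $p>p_{\rm St}$ and the result is known. Otherwise (3.4) holds. The hypothesis $p>p_*$ is equivalent to
$$a+\frac{pa}3<1-\frac{(d-2)p}4.\tag{3.5}$$
Take $n=2d/(d-2)$ if $d\ge3$, $n$ large and finite if $d=2$, and $n=\infty$ if $d=1$. Put $1/\beta=1-dp/(2n)$. We claim that
$$s^{-a}|U|^p\in L^\beta((0,1);L^{n/p}).\tag{3.6}$$
For $d\ge2$ this follows from (3.4), Sobolev embedding and (3.5).

For $d=1$, let $\chi$ be an $L^2$-normalized bump of width $\sqrt s$ centered at $x_0$. Then $\big|\|\chi U\|_2-|U(x_0)|\big|\lesssim s^{1/4}\|\partial_xU\|_2$. Combining this with (2.4) and (3.4) gives
$$\|U(s')\|_\infty\le\|U(s)\|_\infty+Cs^{1/4-a/3}\qquad(s/2\le s'\le s\le1).$$
Summing dyadically, $\|U(s)\|_\infty\lesssim s^{-\theta}$ for every $\theta>\max(0,\frac a3-\frac14)$. By (3.5) and $a<1$ we may choose $\theta$ with $a+p\theta<1$. This proves (3.6).

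Define an admissible pair by $1/r_0=\frac12-\frac p{2n}$ and $2/q_0=\frac{dp}{2n}$. Each $A\in\{1,\nabla,J(s)\}$ commutes with the linear equation and satisfies $|AF(U)|\lesssim|U|^p|AU|$. Hence
$$\|s^{-a}AF(U)\|_{L^{q_0'}L^{r_0'}}\lesssim\|s^{-a}|U|^p\|_{L^\beta L^{n/p}}\|AU\|_{L^{q_0}L^{r_0}}.$$
On subintervals of a short interval $(0,s_0]$, the first factor on the right is small by (3.6). Strichartz estimates then give $AU\in L^{q_0}((0,s_0);L^{r_0})$, and show that $S(-s)U(s)$ is Cauchy in $\Sigma$ as $s\to0$. By (2.2), $u$ scatters in $\Sigma$. ∎

## 4. Proof of Theorem B

In this section $p<1$ and
$$\sigma:=\frac2p-\frac d2\in\Big(1,\frac d2\Big),\qquad p\sigma=a.$$
The mechanism is that sound waves on a constant background gain energy as the coefficient $s^{-a}$ grows. Because $\sigma>1$, many small copies of such a wave fit into a small ball of $\Sigma$.

For $\psi\in C_c^\infty$ and $s\le1$, equation (2.1) gives
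$$|\langle U(s)-U(0),\psi\rangle|\le C_\psi s^{1-a}(M+M^{1+p}),\qquad M=\sup_{s'\le s}\|U(s')\|_{L^2(\operatorname{supp}\psi)}.\tag{4.1}$$
So $\langle U(0),\psi\rangle$ depends continuously on $u_0\in\Sigma$. It follows that
$$\Psi(u_0):=\|xu_+\|_2=\|\nabla U(0)\|_2\in[0,\infty]$$
is lower semicontinuous on $\Sigma$.

### 4.1. Amplification

**Lemma 4.1.** The ratio $\Psi(u_0)/\|xu_0\|_2$ is unbounded on $\Sigma\setminus\{0\}$.

*Proof. Step 1: an oscillator.* Let $\alpha''+(1+\Lambda s^{-a})\alpha=0$, with $\alpha(0)=0$ and $\alpha'(0)=1$. The energy
$$H(s)=\alpha'^2+(1+\Lambda s^{-a})\alpha^2$$
is nonincreasing. We claim that $H(1)\to0$ as $\Lambda\to\infty$.

Let $\theta=\Lambda^{-1/(2-a)}$. The function $\theta^{-1}\alpha(\theta z)$ converges in $C^1_{\rm loc}[0,\infty)$ to the solution of $\gamma''+z^{-a}\gamma=0$ with the same data. This solution is a multiple of
$$\sqrt z\,J_{1/(2-a)}\big(\tfrac2{2-a}z^{1-a/2}\big),$$
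where $J_\nu$ is the Bessel function. Its energy $\gamma'^2+z^{-a}\gamma^2$ is $O(z^{-a/2})$. For fixed $z$ and large $\Lambda$ we have $H(1)\le H(\theta z)$, and $H(\theta z)$ converges to this energy. The claim follows.

*Step 2: a periodic solution.* Fix $\Lambda$, and define $A>0$ by $pA^p=\Lambda$. Let $V(s,x_1)$ be the periodic solution of (2.1) with
$$V(0)=A(1+i\delta\cos\sqrt2x_1).$$
It is global in $H^1$ of the circle, because $s^{-a}$ is locally integrable, $H^1\subset L^\infty$, and the energy is nonincreasing for $s>0$. Since $F$ is smooth away from zero, linearization gives, uniformly on $[0,1]$,
$$V=Ae^{-iA^ps^{1-a}/(1-a)}\Big(1+\delta(\alpha+i\alpha')\cos\sqrt2x_1+O_{H^1}(\delta^2)\Big).$$

Write $\operatorname{Av}$ for the spatial mean. Put $G(\rho)=\frac2{p+2}\rho^{1+p/2}$, and let $\bar\rho=\operatorname{Av}|V|^2$, which is conserved. The relative energy
$$E_{\rm rel}(s)=\tfrac12\operatorname{Av}|\partial_1V|^2+s^{-a}\big(\operatorname{Av}G(|V|^2)-G(\bar\rho)\big)$$
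has derivative $-as^{-a-1}(\operatorname{Av}G(|V|^2)-G(\bar\rho))$. This is nonpositive by Jensen's inequality. Taylor expansion gives $E_{\rm rel}(1)=\frac12A^2\delta^2H(1)+O(\delta^3)$. Fix $\delta$ small, and then $s_1$ large, so that the full mean energy satisfies
$$E_{\rm rel}(s_1)+s_1^{-a}G(\bar\rho)\le A^2\delta^2H(1).$$

*Step 3: localization.* Let $\chi_R$ be a cutoff equal to $1$ on $[0,R]^d$, supported in its unit neighborhood, and with uniformly bounded derivatives. Let $U_R$ be the $\Sigma$-solution with $U_R(s_1)=\chi_RV(s_1)$, and let $u_{0,R}$ be the corresponding datum. By the monotonicity of $K+s^{-a}P$,
$$\|xu_{0,R}\|_2^2\le2R^dA^2\delta^2H(1)+O(R^{d-1}).$$

The bounded function $\chi_RV$ solves (2.1) up to an error of size $O(R^{(d-1)/2})$ in $L^1([0,s_1];L^2)$. By (2.5) and Gronwall's inequality,
$$\|U_R(0)-\chi_RV(0)\|_2=O(R^{(d-1)/2}).$$
Test $\partial_1U_R(0)$ against $\chi_R\partial_1V(0)$. Since $\operatorname{Av}|\partial_1V(0)|^2=A^2\delta^2$, we get $\Psi(u_{0,R})^2\ge R^d(A^2\delta^2-o(1))$. The squared ratio is therefore at least $1/(2H(1))-o(1)$ as $R\to\infty$. Step 1 finishes the proof. ∎

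Fix $N>0$. By Lemma 4.1, density and lower semicontinuity, there is $b_0$ with
$$0\ne\phi:=\mathcal F^{-1}\bar b_0\in C_c^\infty,\qquad\Psi(b_0)>N\|\nabla\phi\|_2.$$
Let $b$ solve (1.1) with datum $b_0$, and let $B=\mathcal Tb$. Choose a vector field $\psi\in C_c^\infty$ with
$$\|\psi\|_2=1,\qquad|\langle B(0),\operatorname{div}\psi\rangle|>N\|\nabla\phi\|_2.\tag{4.2}$$

### 4.2. Two stability lemmas

**Lemma 4.2.** Consider a sequence of $\Sigma$-solutions $U$ and numbers $T,D$ with $T\to\infty$ and $T/D\to0$. Suppose that
$$\|U(T)-S(T)\phi\|_{L^2(|x|<4D)}+\frac1D\int_0^T\|\nabla U\|_{L^2(|x|<4D)}\,ds\to0.\tag{4.3}$$
Then $U(0)\to B(0)$ in distributions.

*Proof.* We have $\|S(T)\phi\|_{L^2(|x|>D/2)}\lesssim T/D$. So (2.4) and (4.3) show that, uniformly on $[0,T]$, the mass of $U$ is bounded on $\{|x|\le2D\}$ and is $o(1)$ on $\{D\le|x|\le2D\}$.

Let $0\le\chi\le1$ be a cutoff at scale $D$, equal to $1$ for $|x|\le D$ and supported in $|x|\le2D$. Then $v=\chi U$ satisfies
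$$i\partial_sv+\tfrac12\Delta v=s^{-a}\chi F(U)+o_{L^1L^2}(1).$$
Fix $s_1\in(0,1)$ and work on $[s_1,T]$. Since $\chi|F(U)|\le|U|^{p+a}|v|^{1-a}$, Hölder's inequality gives, for any measurable set $\Omega$,
$$\|s^{-a}1_\Omega\chi F(U)\|_{L^2L^{2d/(d+2)}}\le s_1^{-a/2}\|U\|_{L^\infty L^2(\Omega)}^{p+a}\|v\|_{L^2L^{2d/(d-2)}}^{1-a}.$$
First take $\Omega=\{|x|\le2D\}$. As $1-a<1$, the endpoint Strichartz estimate bounds $v$ in $L^2L^{2d/(d-2)}$. Next take $\Omega$ to be the annulus. This shows that $s^{-a}(\chi F(U)-F(v))\to0$ in $L^2L^{2d/(d+2)}$.

Hence $\mathcal Tv$ solves (1.1) on $[1/T,1/s_1]$ up to an error that tends to zero in dual Strichartz norms. Also $\mathcal Tv(1/T)\to b_0$ in $L^2$. The $L^2$ stability of the mass-subcritical equation on bounded intervals gives $v(s_1)\to B(s_1)$ in $L^2$. Now let $s_1\to0$, using (4.1). ∎

**Lemma 4.3.** Fix $s_0>0$ and a $\Sigma$-solution $U^0$ with datum $u_0$. Let $Z_n$ be bounded in $\Sigma$ and tend to $0$ in $L^2$. Let $u_0^n$ be the datum of the $\Sigma$-solution equal to $U^0(s_0)+Z_n$ at time $s_0$. Then
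$$\|u_0^n-u_0\|_\Sigma=\|\nabla Z_n\|_2+\|J(s_0)Z_n\|_2+o(1).$$

*Proof.* On $[0,1/s_0]$ the solutions $u^n$ of (1.1) converge uniformly to $u$ in $L^2$ and are bounded in $H^1$. So they converge uniformly in $L^{p+2}$.

Let $A=\nabla$ or $A=J(t)$. By conservation of energy and the pseudo-conformal law, respectively, $\|Au^n\|_2^2-\|Au\|_2^2$ changes by $o(1)$ between $t=0$ and $t=1/s_0$. By weak convergence it equals $\|A(u^n-u)\|_2^2+o(1)$ at both times. Now use (2.2). ∎

### 4.3. Many small copies

Fix $u_0\in\Sigma$ with $\Sigma$-solution $U^0$, and fix $\varepsilon>0$. We construct $\tilde u_0$ with
$$\|\tilde u_0-u_0\|_\Sigma\le3\varepsilon,\qquad\Psi(\tilde u_0)\ge N\varepsilon/2.\tag{4.4}$$
Constants may depend on $u_0,\varepsilon,\phi$, but not on the parameters $\lambda$ and $s_0$ below.

Equation (2.1) is invariant under $U^\lambda(s,x)=\lambda^{d/2-\sigma}U(\lambda^2s,\lambda x)$. For small $\lambda$ put
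$$n=\Big\lfloor\frac{\varepsilon^2\lambda^{2-2\sigma}}{\|\nabla\phi\|_2^2}\Big\rfloor,\qquad L=\frac{\|\nabla\phi\|_2}{4\|\phi\|_2},\qquad D=c_dL\lambda^{-2}n^{-1/d},\qquad T=\log\frac1\lambda.$$
Since $1<\sigma<d/2$, we have $n\to\infty$ and $\lambda^{-1}\lesssim D=o(\lambda^{-2})$. If $c_d$ is small, there are points $x_1,\dots,x_n$ in $\{2L\le\lambda^2|x|\le3L\}$ at mutual distances at least $10D$.

Define a free wave $Z$ by
$$Z^\lambda(s)=\sum_jS(s)\phi(\cdot-x_j).$$
The summands have disjoint supports at $s=0$. Therefore
$$\|Z\|_2\le\frac{\varepsilon\lambda}{4L},\qquad\|\nabla Z\|_2\le\varepsilon,\qquad\|J(s)Z(s)\|_2=\|xZ(0)\|_2\le\varepsilon.$$

For $s_0\in(0,1)$, let $U$ be the $\Sigma$-solution with $U(s_0)=U^0(s_0)+Z(s_0)$, and let $\tilde u_0$ be its datum. By Lemma 4.3, the first inequality in (4.4) holds once $\lambda$ is small in terms of $s_0$. The quantity $s^aK+P$ for $U$ is bounded at $s_0$ uniformly in both parameters, so (2.3) gives
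$$\|\nabla U(s)\|_2\lesssim s^{-a/2}\qquad(0<s\le s_0).\tag{4.5}$$

*The copies evolve linearly until $s=\lambda^2T$.* For $s\ge1$,
$$|S(s)\phi(x)|\lesssim s^{-d/2}\langle x/s\rangle^{-d-1}.\tag{4.6}$$
Thus $\|Z^\lambda(s)\|_\infty\lesssim s^{-d/2}(1+(s/D)^d)$. By scaling,
$$\int_{\lambda^2T}^1s^{-a}\|Z\|_\infty^p\,ds\lesssim\int_T^{\lambda^{-2}}s^{-2}\big(1+(s/D)^{dp}\big)ds\lesssim\frac1T+\lambda^2n^p.$$
This tends to zero, since $\lambda^2n^p\lesssim\lambda^{2-2a+2p}$.

Let $\chi$ vanish for $|x|\le L/(2\lambda)$ and equal $1$ for $|x|\ge L/\lambda$, with $0\le\chi\le1$ and $|\nabla\chi|\lesssim\lambda$. For $w=U-Z$, the localized $L^2$ identity, (2.5) and (4.5) give
$$\big|\partial_s\|\chi w\|_2\big|\le C\lambda s^{-a/2}+s^{-a}\|Z\|_\infty^p\big(\|\chi w\|_2+C\lambda\big).$$
For fixed $s_0$ we have $\|\chi w(s_0)\|_2=o(\lambda)$, because $xU^0(s_0)\in L^2$. Hence
$$\limsup_{\lambda\to0}\lambda^{-1}\|\chi w(\lambda^2T)\|_2\lesssim s_0^{1-a/2}.$$
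Choose a sequence $s_0\to0$, $\lambda\to0$ along which $\|\tilde u_0-u_0\|_\Sigma\le3\varepsilon$ and $\|\chi w(\lambda^2T)\|_2=o(\lambda)$. After rescaling,
$$\|U^\lambda(T)-Z^\lambda(T)\|^2_{L^2(|x|\ge L\lambda^{-2})}=o(n).\tag{4.7}$$

*At least half of the copies are amplified.* Let $\theta_j$ be the left side of (4.3) for $U^\lambda(\cdot,\cdot+x_j)$. The balls of radius $4D$ about the $x_j$ are disjoint and lie in the region of (4.7). On each ball, the other summands of $Z^\lambda(T)$ have total $L^2$ norm $O((T/D)^{d/2+1})$, by (4.6). By (4.5), $\|\nabla U^\lambda(s)\|_2\lesssim\sqrt n\,(\lambda^2s)^{-a/2}$. Cauchy–Schwarz now gives
$$\frac1n\sum_j\theta_j\lesssim o(1)+\frac1D\int_0^T(\lambda^2s)^{-a/2}ds\lesssim o(1)+\lambda^{1-a}T\to0.$$

At least half of the indices have $\theta_j$ at most twice this mean. Lemma 4.2 applies to every sequence of such indices. By (4.2), eventually all of them satisfy
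$$|\langle U^\lambda(0),\operatorname{div}\psi(\cdot-x_j)\rangle|\ge N\|\nabla\phi\|_2.$$
The translates of $\psi$ are orthonormal, so
$$\Psi(\tilde u_0)^2=\lambda^{2\sigma-2}\|\nabla U^\lambda(0)\|_2^2\ge\lambda^{2\sigma-2}\,\frac n2N^2\|\nabla\phi\|_2^2\ge\frac{N^2\varepsilon^2}4.$$
This proves (4.4).

Since $N$ is arbitrary, each open set $\{\Psi>M\}$ is dense. By Baire's theorem, $\{\Psi=\infty\}$ is a dense $G_\delta$. Intersecting it with its complex conjugate treats $u_-$ as well. ∎

## 5. Proof of Theorem C

Now $d=3$, $p=1$ and $a=1/2$. By (2.2), we must solve (2.1) with the profile $f(s)=S(-s)U(s)$ continuous in $\dot H^{1/2}$ on the closed interval $[0,\infty]$.

### 5.1. Reduction to an a priori estimate

Set
$$\|U\|_{X(I)}=\|s^{-1/4}U\|_{L^2(I;L^6)},\qquad\|U\|_{Y(I)}=\|s^{-1/4}|\nabla|^{1/2}U\|_{L^2(I;L^3)}.$$
Sobolev embedding gives $\|U\|_X\lesssim\|U\|_Y$. Under $\mathcal T$, the $Y$ norm becomes the spacetime norm in Theorem C.

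We use the Lorentz-space Strichartz estimate and the Killip–Visan difference estimate, both recorded in [GSWY, Section 2]:
$$\|S(s)\varphi\|_{L^{4,2}_sL^3_x}\lesssim\|\varphi\|_2,$$
$$\||\nabla|^{1/2}(F(v)-F(w))\|_2\lesssim\|v\|_6\||\nabla|^{1/2}(v-w)\|_3+\|v-w\|_6\||\nabla|^{1/2}w\|_3.$$
Since $s^{-1/4}\in L^{4,\infty}$, Duhamel's formula with forcing in $L^1\dot H^{1/2}$ gives
$$\|f\|_{L^\infty(I;\dot H^{1/2})}+\|U\|_{Y(I)}\lesssim\|f(s_0)\|_{\dot H^{1/2}}+\|U\|_{X(I)}\|U\|_{Y(I)}$$
for $s_0\in I\subset[0,\infty]$. The same bound holds for the difference of two solutions, with last term $(\|U\|_Y+\|\tilde U\|_Y)\|U-\tilde U\|_Y$.

By contraction in $Y$, any value $f(s_0)$, with $s_0\in[0,\infty]$, determines a unique maximal solution on a relatively open subinterval of $[0,\infty]$. If its $X$ norm is finite, subdivision shows that its $Y$ norm is finite. Then $f$ has limits at both endpoints, so the lifespan is all of $[0,\infty]$.

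If this holds for every solution, then $f(0)\leftrightarrow f(\infty)$ is a bijection. Subdivision and the difference bound make it locally Lipschitz in both directions.

It therefore suffices to prove that **every maximal solution has finite $X$ norm**. By scaling, assume that its lifespan contains $s=1$.

### 5.2. The range $s\ge1$

Let $V(s)=S(s)e^{s\Delta}f(1)$ and $W=U-V$. Put
$$c(s)=s^{1/8}\||\nabla|^{3/4}e^{s\Delta/2}f(1)\|_2.$$
By Plancherel, the suprema of $c$ over the intervals $[2^k,2^{k+1}]$ are square summable. Sobolev embedding and heat kernel bounds give
$$s^{1/8}\|V\|_4+s^{1/4}\|V\|_6+s^{1/2}\|V\|_\infty+s^{3/4}\|\Delta V\|_2\lesssim c(s).$$
In particular $V\in X([1,\infty))$.

We have $W(1)=(1-e^\Delta)U(1)\in L^2$ and
$$i\partial_sW+\tfrac12\Delta W=s^{-1/2}F(U)-i\Delta V.$$
The right side is in $L^1_{\rm loc}L^2$, since $\|U\|_4^2\le\|U\|_3\|U\|_6$. So $W$ is continuous in $L^2$. By (2.5),
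$$\partial_s\|W\|_2\le s^{-1/2}\big(\|V\|_\infty\|W\|_2+\|V\|_4^2\big)+\|\Delta V\|_2.$$
Thus $n(s)=s^{-1/4}\|W\|_2$ satisfies $sn'\le(-\frac14+Cc)n+Cc$. Since $Cc\le\frac18+C'c^2$ and $c\in L^2(ds/s)$, we obtain
$$n(s)\lesssim s^{-1/8}n(1)+\int_1^s(s'/s)^{1/8}c(s')\,\frac{ds'}{s'}.$$

Let $s^*>1$ be a finite time in the lifespan, and set $I_k=[2^k,2^{k+1}]\cap[1,s^*]$. By Young's inequality, $n_k=\sup_{I_k}(n+c)$ is bounded in $\ell^2$ independently of $s^*$.

Apply Strichartz estimates on $I_k$, using $|F(U)|\le2|V|^2+2|W|^2$ and $\|W^2\|_{6/5}\le\|W\|_2^{3/2}\|W\|_6^{1/2}$. This gives
$$\|W\|_{X(I_k)}\lesssim n_k+n_k^{3/2}\|W\|_{X(I_k)}^{1/2}.$$
Hence $\|W\|_{X(I_k)}\lesssim n_k+n_k^3$. Summing squares bounds $\|U\|_{X([1,s^*])}$ independently of $s^*$.

### 5.3. The range $s\le1$

We average mollified energies over all lengths below $\epsilon\sqrt s$. This is a scale-invariant variant of the I-method [CKSTT]. The weight in the average is chosen so that the positive term in (2.3) absorbs every commutator error.

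**Mollification estimates.** Let $U_\ell=e^{\ell^2\Delta}U=k_\ell*U$ and $\delta_yU=U(\cdot-y)-U$. Define
$$\omega_q(s,\ell)^2=\ell^{-2}\int k_{2\ell}(y)\|\delta_yU(s)\|_q^2\,dy.$$
Since $k_\ell+\ell|\nabla k_\ell|\lesssim k_{2\ell}$, we have
$$\|\nabla U_\ell\|_q+\ell^{-1}\|U-U_\ell\|_q\lesssim\omega_q.$$
Hölder's inequality and Plancherel give
$$\omega_3^2\le\omega_2\omega_6,\qquad\omega_2^2\sim\int\min(|\xi|^2,\ell^{-2})|\hat U|^2.\tag{5.1}$$

Let $R_\ell=k_\ell*F(U)-F(U_\ell)$. Then $R_\ell(x)$ and $\nabla R_\ell(x)$ are the integrals of
$$F(U(x-y))-F(U_\ell(x))-DF(U_\ell(x))\big(U(x-y)-U_\ell(x)\big)$$
against $k_\ell(y)$ and $\nabla k_\ell(y)$, respectively. Because $DF$ is globally Lipschitz, we obtain a commutator bound of Constantin–E–Titi type [CET]:
$$\|R_\ell\|_{q/2}+\ell\|\nabla R_\ell\|_{q/2}\lesssim\ell^2\omega_q^2\qquad(q\ge2).\tag{5.2}$$

**The functional.** Put
$$e(s,\ell)=\tfrac{\sqrt s}2\|\nabla U_\ell\|_2^2+\tfrac23\|U_\ell\|_3^3,\qquad\ell_0=\epsilon\sqrt s,$$
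$$\mathcal E(s)=\int_0^1(1-\sqrt z)\,e(s,z\ell_0)\,dz,\qquad\mathcal D(s)=s^{-1/2}\int_0^1\sqrt z\,\omega_2(s,z\ell_0)^2\,dz.$$
The function $\mathcal E$ is continuous. Integrating the Fourier multipliers in $z$ shows that its kinetic part is comparable to
$$\epsilon^{-1}\int\min(\ell_0|\xi|^2,|\xi|)\,|\hat U|^2.\tag{5.3}$$
In the same way,
$$\mathcal D\sim s^{-1/2}\int|\xi|^2\min\big(1,(\ell_0|\xi|)^{-3/2}\big)|\hat U|^2\sim s^{-1/2}\int_0^1\sqrt z\,\|\nabla U_{z\ell_0}\|_2^2\,dz.\tag{5.4}$$
In particular $\mathcal D\gtrsim s^{-1/2}\omega_2(s,\ell_0)^2$.

Let $H_\ell=-\frac12\Delta U_\ell+s^{-1/2}F(U_\ell)$. Then $i\partial_sU_\ell=H_\ell+s^{-1/2}R_\ell$, and all these terms lie in $L^2$. At fixed $\ell$,
$$\partial_se=\frac{\|\nabla U_\ell\|_2^2}{4\sqrt s}+2\operatorname{Im}\int R_\ell\bar H_\ell.$$
By (5.2), the last term is $O(\ell\omega_3^3+s^{-1/2}\|U\|_3^2\ell^2\omega_6^2)$. Integration by parts also gives
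$$\big|\ell\partial_\ell\|U_\ell\|_3^3\big|\lesssim\ell^2\|U_\ell\|_\infty\|\nabla U_\ell\|_2^2\lesssim\ell\|U\|_3\omega_2^2.$$
Consequently, for fixed $z$ and $\ell=z\ell_0(s)$,
$$\frac d{ds}e(s,z\ell_0)=\frac1{4\sqrt s}\,\partial_z\big(z\|\nabla U_{z\ell_0}\|_2^2\big)+O(\mathcal R),\tag{5.5}$$
where
$$\mathcal R=\ell\,\omega_2^{3/2}\omega_6^{3/2}+s^{-1/2}\|U\|_3^2\,\ell^2\omega_6^2+s^{-1}\|U\|_3\,\ell\,\omega_2^2.$$

Integrate the main term of (5.5) by parts against $1-\sqrt z$. The boundary term at $z=0$ vanishes, since $\ell\|\nabla U_\ell\|_2^2\to0$ for $U\in\dot H^{1/2}$. The result is
$$\frac1{8\sqrt s}\int_0^1\sqrt z\,\|\nabla U_{z\ell_0}\|_2^2\,dz\ge c_0\mathcal D,\tag{5.6}$$
with an absolute constant $c_0>0$, by (5.4).

**The bootstrap.** Fix $s_1\in(0,1)$ in the lifespan. From now on, implicit constants depend only on $s_1$. Let $\eta\in(0,1)$ be a small constant, chosen below. By (5.3) and the compactness of $U([s_1,1])$ in $\dot H^{1/2}$, we can choose $\epsilon\le\eta$ so that $\mathcal E\le\eta/\epsilon$ on $[s_1,1]$.

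Suppose that $s_*\in(0,s_1]$ is in the lifespan and that $\mathcal E\le2\eta/\epsilon$ on $[s_*,1]$. Then (5.1) and (5.3) give
$$\ell\omega_2^2\lesssim\eta\quad(\ell\le\ell_0),\qquad\|U-U_{\ell_0}\|_{\dot H^{1/2}}^2\lesssim\eta.\tag{5.7}$$
Also $\|U_{\ell_0}\|_3^3\lesssim\mathcal E$, because the heat flow contracts $L^3$. Hence
$$M:=1+\sup_{[s_*,1]}\|U\|_3\quad\text{satisfies}\quad\epsilon M^3\lesssim\eta.\tag{5.8}$$

Partition $[s_*,1]$ into intervals $I=[s_I',s_I]$ with $s_1^2\le s_I'/s_I\le s_1$. We have $\|\delta_yF(U)\|_{6/5}\lesssim M\|\delta_yU\|_2$. Apply the endpoint Strichartz estimate to $\delta_yU$ and average over the initial time in $I$:
$$\int_I\|\delta_yU\|_6^2\,ds\lesssim M^2\int_I\|\delta_yU\|_2^2\,\frac{ds}s.$$

Fix $z$, and write $Q=\int_Is^{-1/2}\omega_2(s,z\ell_0)^2ds$. The length $\ell=z\ell_0(s)$ varies by a bounded factor on $I$. Integrating the last estimate against the widest of the kernels $k_{2\ell}$, and using (5.1), gives
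$$\int_I\omega_6(s,z\ell_0)^2\,ds\lesssim M^2s_I^{-1/2}Q.\tag{5.9}$$
In the first term of $\mathcal R$, bound one factor $\omega_2$ by (5.7). Hölder's inequality then gives
$$\int_I\ell\,\omega_2^{3/2}\omega_6^{3/2}\lesssim(\eta z\epsilon\sqrt{s_I})^{1/2}\Big(\int_I\omega_2^2\Big)^{1/4}\Big(\int_I\omega_6^2\Big)^{3/4}\lesssim(\eta\,\epsilon M^3z)^{1/2}Q.$$
The other two terms of $\mathcal R$ contribute $O(z^2\epsilon^2M^4Q)$ and $O(z\epsilon MQ)$. By (5.8),
$$\int_I\mathcal R\,ds\lesssim\eta\sqrt z\,Q.$$

Sum over $I$ and integrate in $z$. With (5.5) and (5.6), this yields
$$\mathcal E(s_*)+(c_0-C\eta)\int_{s_*}^1\mathcal D\,ds\le\mathcal E(1)\le\eta/\epsilon.$$
Choose $\eta$ so that $C\eta\le c_0/2$. The bootstrap then closes by continuity, and $\int_{s_*}^1\mathcal D\lesssim\eta/\epsilon$ for every positive $s_*\le s_1$ in the lifespan.

Finally,
$$\|U\|_6\lesssim\|\nabla U_{\ell_0}\|_2+\|U-U_{\ell_0}\|_6\lesssim\omega_2(s,\ell_0)+\ell_0\omega_6(s,\ell_0).$$
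Using (5.9) with $z=1$, we get
$$\|U\|_{X(I)}^2\lesssim(1+\epsilon^2M^2)\int_Is^{-1/2}\omega_2(s,\ell_0)^2\,ds\lesssim\int_I\mathcal D\,ds.$$
Summing over $I$ bounds $\|U\|_{X([s_*,1])}$ independently of $s_*$. Together with §5.2, this proves Theorem C. ∎
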